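\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cF}{\mathcal{F}}

\title{Only Forests Can Be Listed in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which fixed patterns $H$ can be detected or listed in near-linear time, assuming that triangle detection in graphs of maximum degree $\sqrt n$ requires $n^{2-o(1)}$ time. If $H$ is a forest, it is known that its $t$ copies in a graph of size $m$ can be listed in $\tilde O(m+t)$ time. We prove that for \emph{every} other $H$, even deciding whether there is a copy cannot be done in $O(m^{1.0001})$ time. The exponent does not depend on $H$, so there is a gap between forests and all other patterns.

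Under the same assumption, Abboud, Bringmann, Khoury, and Zamir [STOC, 2022] proved a super-linear lower bound for the case where $H$ is a cycle.
\end{abstract}

\section{Introduction}

Which patterns can be found in a graph in about the time it takes to read the graph? For a fixed graph $H$, the \emph{$H$-detection} problem asks whether the input has a subgraph isomorphic to $H$, and the \emph{$H$-listing} problem asks for all $t$ such subgraphs.\footnote{Graphs are simple, undirected and uncolored, and subgraphs need not be induced. The size $m$ of a graph is its number of nodes plus edges. Algorithms may be randomized with bounded error, and hidden constants may depend on $H$.} When $H$ is a forest, color-coding solves both problems in near-linear time~\cite{AYZ95}.

In the \emph{colored} formulation, where each node of the input is told which node of $H$ it may play, forests are the only such patterns under standard assumptions~\cite{BDG07,BB13,BG25}. Without colors, a bipartite pattern can be much easier, because a graph with few copies of it must be sparse. Abboud, Khoury, Leibowitz, and Safier~\cite{AKLS22}, and independently Jin and Xu~\cite{JX23}, used this to list $4$-cycles in $\tilde O(m^{4/3}+t)$ time. Very recently the bound $O(m^{2k/(k+1)}+t)$ was reached for $2k$-cycles, for every $k$~\cite{Even26}. Could the same effect bring some pattern with a cycle down to linear time, or arbitrarily close to it?

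We show that it cannot. We assume the \emph{Triangle Hypothesis}: for no $\varepsilon>0$ can triangles be detected in $O(n^{2-\varepsilon})$ time in $n$-node graphs of maximum degree $\sqrt n$.

\begin{theorem}\label{thm:main}
Let $H$ be any fixed graph that contains a cycle. If $H$-detection can be solved in $O(m^{1.0001})$ time, then triangle detection in $n$-node graphs of maximum degree $\sqrt n$ can be solved in $O(n^{1.9999})$ time.
\end{theorem}

\begin{corollary}\label{cor:main}
Under the Triangle Hypothesis, the following are equivalent for every graph $H$:
(1) $H$ is a forest;
(2) $H$-listing can be solved in $\tilde O(m+t)$ time;
(3) $H$-listing can be solved in $O(m^{1.0001}\cdot f(t))$ time for some function $f$;
(4) $H$-detection can be solved in $O(m^{1.0001})$ time.
\end{corollary}

The closest earlier result is by Abboud, Bringmann, Khoury, and Zamir~\cite{ABKZ22}. They introduced short cycle removal, and proved under the Triangle Hypothesis that $k$-cycle detection needs $\Omega(m^{1.1194})$ time for every $k\ge4$. This does not extend directly to patterns that merely contain a cycle, since without colors a lower bound for a subgraph of $H$ does not automatically transfer to $H$. The usual way to recover the colors is to pass to the core of $H$ (see, e.g.,~\cite{DV22}), but the core of a bipartite pattern is a single edge. The same obstacle is familiar from parameterized complexity, where bicliques~\cite{Lin18} and grids~\cite{CGL17} each needed their own reduction. To the best of our knowledge, no super-linear lower bound was known for all patterns with a cycle, even with an exponent depending on $H$.

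Our exponent is small, and we do not decide whether $m^{4/3}$ is optimal for $4$-cycles. The matching lower bounds for enumerating them~\cite{ABF23,JX23} rest on the $3$-SUM Conjecture, which Alman and Vassilevska Williams~\cite{AV26} have refuted. Their algorithm is for lopsided graphs and does not refute the Triangle Hypothesis.

\paragraph{Earlier ideas:} Section~\ref{sec:thin} follows the plan of~\cite{ABKZ22}: remove dense pieces by matrix multiplication, split the graph at random, and delete the surviving $4$-cycles. We add a second round of removal, based on walks of length three, and an analysis that covers subgraphs of every constant size. Our parameters use the recent bound $\omega\le 9/4$ on the matrix multiplication exponent~\cite{OpenAI26,ABZ26}. Lemma~\ref{lem:tree} uses the closures of rooted trees from the theory of tree-depth~\cite{NO06}, and its main step is modeled on a move of the hydra game of Kirby and Paris~\cite{KP82}.

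\section{Upper and Lower Bounds for $H$-Listing}

Section~\ref{sec:warmup} recalls the algorithm for forests. The rest of the paper, starting with an overview in Section~\ref{sec:overview}, proves the lower bound for all other patterns.

\subsection{Warm-up: An $\tilde O(m+t)$ algorithm for forests}\label{sec:warmup}

\begin{observation}[\cite{AYZ95,Yan81}]\label{obs:forest}
If $H$ is a forest, then $H$-listing can be solved in $\tilde O(m+t)$ time.
\end{observation}
\begin{proof}
Color each node of the input by a random node of $H$. The copies of $H$ that respect the colors are the answers to an acyclic join, so they can be listed in $\tilde O(m+t)$ time~\cite{Yan81}. Each copy respects the colors with constant probability. Repeat $O(\log m)$ times and remove duplicates.
\end{proof}

Thus (1) implies (2) in Corollary~\ref{cor:main}, and clearly (2) implies (3). To get (4) from (3), stop the algorithm and answer yes when it exceeds its time bound for $t=0$. The implication from (4) to (1) is Theorem~\ref{thm:main}.

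\subsection{An $m^{1.0001}$ lower bound}\label{sec:overview}

Given a tripartite graph $J$ with parts $A,B,C$, we would like to build a graph of linear size that contains $H$ exactly when $J$ has a triangle. Here is a first attempt. Pick an edge $uv$ on a cycle of $H$. Let the nodes of $A$ play $u$, let the nodes of $C$ play $v$, and replace each node of $B$ by a copy of $H-\{u,v\}$. A triangle then gives a copy of $H$. But copies can also arise without any triangle, for three different reasons.

First, a node of $B$ has many neighbors, so its copy of $H-\{u,v\}$ sees many clones of $u$ and $v$. For $H=K_{2,3}$ these clones already form a copy of $H$. Second, $H$ may have several identical $2$-connected blocks. If we tie one of them to the triangle, the others get replicated, and the replicas may combine into a copy of $H$. Third, a bipartite $H$ may simply sit inside $J$.

The third problem suggests requiring $J$ to have no short cycles other than triangles. We do not know how to achieve this. Even a random-like graph of polynomial degree has cycles of length $5$, $6$ and so on, and finding them looks no easier than finding a triangle. We use a weaker property, which such graphs do have at every constant scale once their degree is small enough and their triangles and $4$-cycles are removed.

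\begin{definition}
An \emph{ear} of a graph $F$ is a path whose internal nodes have degree two in $F$. An ear is \emph{long} if it has at least five edges, or if it has four edges and its ends are adjacent in $F$. A graph is \emph{$h$-thin} if each of its $2$-connected subgraphs with at most $h$ nodes has a long ear.
\end{definition}

Here $2$-connected graphs have at least three nodes. A cycle has a long ear exactly when its length is at least five. We will show that thinness is enough to defeat all three problems, if we replace the first attempt by a construction that is extremal in a suitable sense.

\paragraph{A road-map.} In Section~\ref{sec:embed} we prove the Embedding Theorem: for every $H$ with a cycle, $H$-detection can tell graphs with a triangle from $h$-thin graphs, where $h$ depends on $H$. In Section~\ref{sec:thin} we prove that telling them apart is hard, with an exponent that does not depend on $h$, and conclude Theorem~\ref{thm:main}.

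\subsection{The Embedding Theorem}\label{sec:embed}

\begin{theorem}\label{thm:embed}
Let $H$ be a graph that contains a cycle, and let $h=|E(H)|$. From a tripartite graph $J$ we can build in linear time a graph $\Gamma_H(J)$ with the following properties. If $J$ has a triangle, then $\Gamma_H(J)$ contains $H$. If $J$ is $h$-thin, then $\Gamma_H(J)$ does not contain $H$.
\end{theorem}

The proof uses three lemmas. Lemmas~\ref{lem:necklace} and~\ref{lem:tree} handle a $2$-connected pattern $K$, and Lemma~\ref{lem:connected} passes to connected patterns. In the first two lemmas the construction is \emph{labeled}. This means that each node of $\Gamma_K(J)$ carries at most one label from $V(K)$, and a triangle gives a copy of $K$ in which each $w\in V(K)$ is played by a node labeled $w$.

We will use the following standard fact. A graph with at least two edges and no isolated nodes is $2$-connected if and only if its edges cannot be split into two non-empty sets that share at most one node.

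A \emph{necklace of length $L\ge3$} in $K$ consists of distinct nodes $z_1,\dots,z_L$ and a partition of $E(K)$ into non-empty sets $E_1,\dots,E_L$, called \emph{beads}. We require that $z_i$ touches only $E_{i-1}$ and $E_i$ (indices modulo $L$), and that every other node touches only one bead. For example, a node of degree two in a $2$-connected graph gives a necklace of length three.

\begin{lemma}\label{lem:necklace}
Theorem~\ref{thm:embed} holds, with a labeled construction, for every $2$-connected $K$ that has a necklace.
\end{lemma}
\begin{proof}
Fix a necklace of maximum length $L$. Let $q=\lfloor L/3\rfloor$, and write $L=L_1+L_2+L_3$ with $L_i\in\{q,q+1\}$. Obtain $J^*$ from $J$ by subdividing the edges of types $AB$, $BC$ and $CA$ into paths of lengths $L_1$, $L_2$ and $L_3$, respectively. The graph $J^*$ maps onto the cycle $z_1,\dots,z_L$ in the natural way, with $A$, $B$ and $C$ going to $z_1$, $z_{L_1+1}$ and $z_{L_1+L_2+1}$. To get $\Gamma_K(J)$, replace each edge of $J^*$ that maps to $z_iz_{i+1}$ by a private copy of the bead $E_i$, attached at the two ends of that edge. Every node is a copy of a node of $K$, which is its label. A triangle of $J$ gives a labeled copy of $K$.

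Suppose that $J$ is $h$-thin and that $\Gamma_K(J)$ has a copy $K'$ of $K$. Let $F^*$ be formed by the edges of $J^*$ whose beads contain an edge of $K'$. A single bead has fewer edges than $K$, so $F^*$ has between $2$ and $h$ edges. A split of the edges of $F^*$ into two sets sharing at most one node would give such a split of $K'$. Hence $F^*$ is $2$-connected. It is therefore the subdivision of a $2$-connected subgraph $F$ of $J$, and $F$ has at most $h$ nodes.

Take a long ear of $F$. It becomes an ear of $F^*$ with some number $\ell$ of edges, and we claim that $\ell\ge L$. If the ear of $F$ has at least five edges, then $\ell\ge5q\ge3q+2\ge L$. If it has four edges, then $\ell\ge4q\ge3q+1$, which suffices unless $L=3q+2$. In that case two of the $L_i$ equal $q+1$. The ends of the ear are adjacent, so they lie in different parts, and its four edges cannot all have the same type. Thus $\ell\ge4q+1\ge L$.

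Partition $E(K')$ into $\ell+1$ sets: one for each bead along the ear, and one for all other edges. The last set is non-empty because $F^*$ is not a path. Only cyclically consecutive sets can share a node, namely the node of the ear between them. All these nodes belong to $K'$, since each set shares at least two nodes with the rest. This is a necklace of length $\ell+1>L$, a contradiction.
\end{proof}

If $K$ has no necklace, we cannot avoid clones. So we first embed $K$ in a larger graph for which cloning makes measurable progress.

\begin{lemma}\label{lem:tree}
Theorem~\ref{thm:embed} holds, with a labeled construction, for every $2$-connected $K$ that has no necklace.
\end{lemma}
\begin{proof}
Let $k=|V(K)|$, and note that $k\le h$. The \emph{closure} of a rooted tree is the graph that joins every node to all its ancestors. Among the rooted trees whose closure contains $K$, consider those of minimum depth $\Delta$. Among these, choose $T$ to minimize the weight
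\[
\sum_{x\text{ at depth }\Delta-1}(2k+1)^{\text{number of children of }x}.
\]
Since $K$ has a cycle, $\Delta\ge2$. Let $u$ be a leaf at depth $\Delta$, let $v$ be its parent, and let $p$ be the parent of $v$. Let $Q$ be the set of the other children of $v$, and let $R=V(T)\setminus(Q\cup\{u,v\})$.

Define a tree $T'$ by deleting $v$ and its children from $T$ and giving $p$ a total of $2k$ new children. Of these, $k$ are leaves, and each of the other $k$ has $|Q|$ children. In the weight, the term $(2k+1)^{|Q|+1}$ is replaced by the smaller number $k+k(2k+1)^{|Q|}$. So $T'$ has smaller depth, or the same depth and smaller weight. Hence \emph{the closure of $T'$ does not contain $K$}.

We build $\Gamma_K(J)$ from the closure of $T$. Each $a\in A$ is a copy of $u$, and each $c\in C$ is a copy of $v$. Each $b\in B$ is replaced by a copy $R_b$ of $R$, with the edges of the closure inside it. The edges of $J$ are replaced as follows.
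\begin{itemize}
\item For an edge $ab$, join $a$ to the ancestors of $u$ in $R_b$.
\item For an edge $bc$, add a private copy $Q_{bc}$ of $Q$, and put the edges of the closure on $R_b\cup\{c\}\cup Q_{bc}$.
\item An edge $ac$ is kept.
\end{itemize}
Since $u$ has no neighbor in $Q$, a triangle of $J$ gives a copy of the whole closure. We fix one copy of $K$ in the closure and use it to define the labels.

Suppose that $J$ is $h$-thin and that $\Gamma_K(J)$ has a copy $K'$ of $K$. Let $\pi$ map $R_b$ and all the sets $Q_{bc}$ to $b$, and fix the nodes of $A\cup C$. It maps each edge to an edge or a node of $J$, so $F=\pi(K')$ is a connected subgraph of $J$ with at most $k$ nodes. A node of $A\cup C$ has only one preimage. As $K'$ is $2$-connected, no such node is a cut node of $F$. There are two cases.
\begin{enumerate}
\item $F$ is a tree. Then all its internal nodes are in the independent set $B$. Also, $F$ is not contained in $A\cup C$, because $K'$ has a cycle. So $F$ is a star centered at some $b\in B$, possibly with no edges. Thus $K'$ lies in $R_b$ together with at most $k$ nodes $a$ and at most $k$ sets $\{c\}\cup Q_{bc}$, and it uses no edge between $A$ and $C$. This puts $K'$ inside the closure of $T'$, a contradiction.

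\item $F$ has a $2$-connected block $F_0$. A long ear of $F_0$ has at least six nodes or spans a $5$-cycle. Since $B$ is independent, the ear contains three nodes $z_1,z_2,z_3\in A\cup C$, which we name in their order along it. For $i=1,2$, let $P_i$ be the part of the ear between $z_i$ and $z_{i+1}$. If $P_i$ is a single edge, let $E_i$ consist of that edge. Otherwise, let $U_i$ be the component of $F-\{z_i,z_{i+1}\}$ that contains the interior of $P_i$, and let $E_i$ consist of the edges of $K'$ with an end in $\pi^{-1}(U_i)$.

Because $F_0$ is a block and $P_i$ is an ear of it, $U_i$ meets $F_0$ only in the interior of $P_i$. So $E_i$ shares only $z_i$ and $z_{i+1}$ with the other edges of $K'$. The node $z_2$ has degree two in $F_0$ and is not a cut node of $F$, so it touches only $E_1$ and $E_2$. The set $E_3$ of the remaining edges is non-empty, since $F_0$ is not a path. Hence $E_1,E_2,E_3$ form a necklace of $K'$, a contradiction.\qedhere
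\end{enumerate}
\end{proof}

Next we deal with repeated blocks. The idea is to find a configuration of blocks that occurs only once in $H$, and is too tightly packed to be assembled from different replicas.

\begin{lemma}\label{lem:connected}
Theorem~\ref{thm:embed} holds for every connected $H$ that contains a cycle.
\end{lemma}
\begin{proof}
Let $K$ be a $2$-connected block of $H$ with the most edges. Then every copy of $K$ in $H$ is a block. A \emph{cluster} in a graph $G$ is a set of copies of $K$. The distance between two clusters is the smallest distance between a node of one and a node of the other.

We define families $\cF_1(G),\cF_2(G),\dots$ of clusters, for all graphs $G$ at once. All members of $\cF_j(G)$ will have the same cardinality $s_j$. Let $\cF_1(G)$ consist of all clusters of cardinality $s_1=1$. As long as $\cF_j(H)$ has at least two members, choose two distinct ones at the smallest possible distance $d_j$, let $s_{j+1}$ be the cardinality of their union, and set
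\[
\cF_{j+1}(G)=\{S\cup S' : S,S'\in\cF_j(G),\ \operatorname{dist}_G(S,S')\le d_j,\ |S\cup S'|=s_{j+1}\}.
\]
The numbers $s_j$ increase strictly, and $\cF_j(H)$ is never empty. So the process stops at some $r$ for which $\cF_r(H)$ has exactly one member $S_r$. Going backwards, we get a chain $S_1\subset\dots\subset S_r$ with $S_j\in\cF_j(H)$. Write $S_1=\{Z\}$, and identify the block $Z$ with $K$.

For $w\in V(Z)$, let $H_w$ be the component of $w$ in $H-E(Z)$. Since $Z$ is a block, these graphs are disjoint, and together with $Z$ they make up $H$. To get $\Gamma=\Gamma_H(J)$, take $\Gamma_K(J)$ from Lemma~\ref{lem:necklace} or~\ref{lem:tree}, and attach a private copy of $H_w$ at every node labeled $w$. We call these copies \emph{replicas}. They are pairwise disjoint. A triangle of $J$ gives a copy of $H$.

Suppose that $J$ is $h$-thin, so that $\Gamma_K(J)$ has no copy of $K$. We claim that each member of $\cF_j(\Gamma)$ lies in one replica, and is there the copy of a member of $\cF_j(H)$. For $j=1$ this holds because $K$ is $2$-connected and each replica is attached at a single node.

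For the induction step, take $S,S'\in\cF_j(\Gamma)$ at distance at most $d_j$, with $|S\cup S'|=s_{j+1}$. Say that $S$ lies in a replica of $H_w$. The member of $\cF_j(H)$ that $S$ copies does not contain $Z$, so it differs from $S_j$ and is at distance at least $d_j$ from it. As $w$ is a node of $Z\in S_j$, the cluster $S$ is at distance at least $d_j$ from the node where its replica is attached. Every other replica is therefore at distance more than $d_j$ from $S$. So $S'$ lies in the same replica. A shortest path between $S$ and $S'$ stays in that replica, and hence $S\cup S'$ copies a member of $\cF_{j+1}(H)$. This proves the claim.

The only member of $\cF_r(H)$ contains $Z$, so the claim shows that $\cF_r(\Gamma)$ is empty. But an embedding of $H$ in $\Gamma$ is injective and does not increase distances, so it would map $\cF_j(H)$ into $\cF_j(\Gamma)$ for every $j$. Hence there is no embedding.
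\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Among the components of $H$ that contain a cycle, let $H_0$ have the most edges. Suppose that $r$ components are isomorphic to it. Let $\Gamma_H(J)$ be the disjoint union of $\Gamma_{H_0}(J)$ and $H-H_0$. A triangle of $J$ gives a copy of $H$. If $J$ is $h$-thin, then every copy of $H_0$ lies in $H-H_0$, where it must be a whole component. There are only $r-1$ of these, while $H$ needs $r$.
\end{proof}

\subsection{Triangles versus thin graphs}\label{sec:thin}

\begin{theorem}\label{thm:thin}
Fix any $h$. Suppose that an $O(m^{1.0001})$-time algorithm accepts the tripartite graphs that have a triangle, and rejects those that are triangle-free and $h$-thin. Then triangle detection in $n$-node graphs of maximum degree $\sqrt n$ can be solved in $O(n^{1.9999})$ time.
\end{theorem}

By taking three copies of each node, we may assume that the input $G$ is tripartite, with at most $d^2$ nodes and maximum degree at most $d=\lceil2\sqrt n\rceil$. We assume that $d$ is large, and we aim for $O(d^{3.9998})$ time. Lemmas~\ref{lem:piece} and~\ref{lem:peel} remove the dense parts of $G$. Lemmas~\ref{lem:theta} and~\ref{lem:random} show that a random induced subgraph of what remains is unlikely to contain an obstruction to thinness.

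We use that two $N\times N$ Boolean matrices can be multiplied in $O(N^{2.251})$ time, which follows from $\omega\le9/4$~\cite{OpenAI26,ABZ26}. By cutting into square blocks, a product with dimensions $a,b,c$ takes $O(abc/\min(a,b,c)^{0.749})$ time.

\begin{lemma}\label{lem:piece}
Let $S,T$ be sets of nodes with $|S|\le s$ and $|T|=t$, and let $0<\rho\le1$. Suppose that $t\le\min(s,d/\rho)$ and $t^{0.749}\ge d^{0.002}/\rho^2$. Then we can decide in $\tilde O(\rho st\cdot d^{0.999})$ time whether some edge between $S$ and $T$ is in a triangle.
\end{lemma}
\begin{proof}
Reading the edges at $S\cup T$ takes $O(sd)$ time, which is within the bound because $\rho t\ge d^{0.002}$. Call a node light if it has at most $\rho td^{-0.001}$ neighbors in $T$. At most $sd\cdot\rho td^{-0.001}$ paths of length two go from $S$ to $T$ through a light node, and we check each of them. At most $d^{1.001}/\rho$ nodes are not light. One matrix product finds all the pairs in $S\times T$ that have a common neighbor among those nodes. It takes $O(st\cdot(d^{1.001}/\rho)/t^{0.749})=O(\rho st\cdot d^{0.999})$ time.
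\end{proof}

Let $\tau=d^{0.627}$. Let $\mathcal R$ be the set of numbers $\rho=2^id^{-0.51}\le1$ with integer $i\ge0$, and for $\rho\in\mathcal R$ let $t_\rho=\lceil d^{0.003}\rho^{-2.68}\rceil$. We will choose a set $Y(x)$ of exceptions for each node $x$. A $2$-path $x,z,y$ is \emph{exceptional} if $y\in Y(x)$. Let $c_2(x,y)$ be the number of common neighbors of $x$ and $y$ if $y\notin Y(x)\cup\{x\}$, and $0$ otherwise. Let
\[
c_3(x,y)=\sum_{y'\in N(y)}c_2(x,y').
\]

\begin{lemma}\label{lem:peel}
In $\tilde O(d^{3.999})$ time, with high probability, we can either find a triangle, or delete edges that are in no triangle and compute sets $Y(x)$ such that the following hold for every $x$.
\begin{enumerate}
\item[(a)] $|Y(x)|\le d^{0.999}$, and $c_2(x,y)\le2\tau$ for all $y$.
\item[(b)] For each $\rho\in\mathcal R$, fewer than $t_\rho$ nodes $y$ have $c_3(x,y)\ge2\rho d^2$.
\end{enumerate}
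\end{lemma}
\begin{proof}
Store the neighbors of each node in an array with $d$ slots. A random step picks a uniform slot, and fails if the slot is empty. Two steps from $x$ reach $y$ with probability $|N(x)\cap N(y)|/d^2$. Three steps, of which the second must avoid $Y(x)\cup\{x\}$, reach $y$ with probability $c_3(x,y)/d^3$. By Chernoff's bound, for a threshold $\theta\ge d^{-1.51}$, we can use $\tilde O(d^{1.51})$ walks to find a set that contains every $y$ reached with probability at least $2\theta$, and no $y$ reached with probability below $\theta$. We call this a \emph{test}. With high probability all tests are correct.

We process the nodes $x$ one at a time, in two phases. To \emph{clear} a pair $(S,T)$ means to apply Lemma~\ref{lem:piece} and, if there is no triangle, to delete all the edges between $S$ and $T$.
\begin{description}
\item[Phase (a).] Test the walks of length two with $\theta=\tau/d^2$, and remove $x$ from the resulting set. If fewer than $t=\lceil d^{0.999}\rceil$ nodes remain, let $Y(x)$ be this set and end the phase. Otherwise, let $T$ consist of $t$ of them, clear $(N(x),T)$, and repeat. Lemma~\ref{lem:piece} applies with $s=d$ and $\rho=\tau/d=d^{-0.373}$, since $0.999\cdot0.749>0.748$. Each node of $T$ has at least $\tau$ neighbors in $N(x)$, so at least $\tau t/2=\rho st/2$ edges are deleted.

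\item[Phase (b).] For each $\rho\in\mathcal R$, test the walks of length three with $\theta=\rho/d$. If the set has fewer than $t_\rho$ nodes, go on to the next $\rho$. Otherwise, let $T$ consist of $t_\rho$ of them. Let $S$ consist of the $s=\lceil d^2/(2\tau)\rceil$ nodes with the most neighbors in $T$, which we find by reading the edges at $T$. Clear $(S,T)$ and repeat. Lemma~\ref{lem:piece} applies, since $t_\rho=O(d^{1.37})$, $\rho t_\rho=O(d^{0.86})$ and $t_\rho^{0.749}\ge d^{0.002}/\rho^2$.

The numbers $c_2(x,y')$ are at most $2\tau$, and their sum is at most $d^2\le2\tau s$. So by the choice of $S$,
\[
\rho d^2t_\rho\le\sum_{y\in T}c_3(x,y)=\sum_{y'}c_2(x,y')\,|N(y')\cap T|\le2\tau\sum_{y'\in S}|N(y')\cap T|.
\]
Hence $\Omega(\rho st_\rho)$ edges are deleted.
\end{description}
When we finish with $x$, it satisfies (a) and (b). Later deletions can only decrease $c_2$ and $c_3$. Each clearing, together with the test that led to it, costs $\tilde O(d^{0.999})$ per deleted edge, and there are at most $d^3$ edges. The other tests cost $\tilde O(d^{3.51})$ in total.
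\end{proof}

From now on, $G$ is the graph left by Lemma~\ref{lem:peel}. A subgraph of $G$ is \emph{clean} if it has no triangle, no $4$-cycle, and no exceptional $2$-path.

\begin{lemma}\label{lem:theta}
For each fixed $v$, the number of clean subdivisions of $K_{2,3}$ with $v$ nodes in $G$ is $O(d^{v-0.02})$.
\end{lemma}
\begin{proof}
Such a subgraph consists of three paths between two nodes $x$ and $y$. Their lengths satisfy $2\le\ell_1\le\ell_2\le\ell_3$ and $\ell_1+\ell_2+\ell_3=v+1$. As there is no $4$-cycle, $\ell_2\ge3$. Fix $x$ and the lengths. Let $M$ be the adjacency matrix of $G$ divided by $d$. Define the vectors $f_2=c_2(x,\cdot)/d^2$ and $f_{\ell+1}=Mf_\ell$. There are at most $d^\ell f_\ell(y)$ clean paths of length $\ell$ from $x$ to $y$. Since there are at most $d^2$ choices for $x$, it suffices to prove that
\begin{equation}\label{eq:theta}
\sum_y f_{\ell_1}(y)f_{\ell_2}(y)f_{\ell_3}(y)=O(d^{-3.02}).
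\end{equation}

The matrix $M$ is non-negative with row and column sums at most $1$, so it increases no $p$-norm. By (a), $\|f_{\ell_1}\|_1\le1$ and $\|f_{\ell_1}\|_\infty\le2d^{-1.373}$. Let $p=2.68$. Split $f_3=c_3(x,\cdot)/d^3$ as $g+g'$, where $g$ keeps the entries below $2d^{-1.51}$. All entries of $f_3$ are at most $1/d$, so each non-zero entry of $g'$ lies in $[2\rho/d,4\rho/d)$ for some $\rho\in\mathcal R$. By (b),
\[
\|g\|_\infty\le2d^{-1.51}\qquad\text{and}\qquad\|g'\|_p^p\le\sum_{\rho\in\mathcal R}t_\rho(4\rho/d)^p=\tilde O(d^{0.003-p}).
\]
Applying $M^{\ell-3}$ splits every $f_\ell$ with $\ell\ge3$ into two vectors with the same bounds, which we again call $g$ and $g'$. By H\"older's inequality,
\begin{align*}
\sum_y f_{\ell_1}(y)f_\ell(y)^2
&\le2\|f_{\ell_1}\|_1\,\|g\|_\infty^2+2\|f_{\ell_1}\|_{p/(p-2)}\,\|g'\|_p^2\\
&\le2\|g\|_\infty^2+2\|f_{\ell_1}\|_\infty^{2/p}\,\|g'\|_p^2\\
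&=O(d^{-3.02})+\tilde O\big(d^{-2-2\cdot1.37/2.68}\big)=O(d^{-3.02}).
\end{align*}
Using this for $\ell=\ell_2$ and $\ell=\ell_3$, the Cauchy--Schwarz inequality gives~\eqref{eq:theta}.
\end{proof}

Let $D=d^{0.0004}$ and $k=\lceil d/D\rceil$.

\begin{lemma}\label{lem:random}
Keep each node of $G$ independently with probability $1/k$. With probability $1-O(d^{-0.008})$, every surviving clean $2$-connected subgraph with at most $h$ nodes has a long ear.
\end{lemma}
\begin{proof}
Fix a $2$-connected graph $F$ with $v\le h$ nodes, girth at least five, and no long ear. There are $O(1)$ such graphs, so it suffices to bound the probability that a clean copy of $F$ survives. Note that $F$ is not a cycle. A path consisting of degree-two nodes of $F$ has at most three nodes, since otherwise it would extend to an ear with five edges.

Order the nodes of $F$ greedily, starting anywhere. If some unplaced node has at least two placed neighbors, place it next and call it \emph{closing}. Otherwise, place a node with exactly one placed neighbor. The nodes that are not closing are \emph{open}. Let $q$ be the number of closing nodes. We claim that $v\le15q$.

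Direct each edge from its earlier end to its later end. An open node has in-degree at most one, and hence out-degree at least one. A closing node has at most two open in-neighbors: once it has two placed neighbors, only closing nodes are placed until its turn. So the number of edges leaving open nodes exceeds the number of open nodes by at most $2q$. Hence at most $2q$ open nodes have out-degree two or more, and the first node is among them. The other open nodes have in-degree and out-degree one, and they form directed paths with at most three nodes each. Each maximal such path is followed by an edge into a closing node, or into an open node of out-degree at least two. There are at most $2q$ edges of each kind. Thus $v\le q+2q+3\cdot4q=15q$. We now consider two cases.
\begin{enumerate}
\item $q\ge3$. Choose a clean copy of $F$ node by node in this order. There are at most $d^2$ choices for the first node and $d$ for each other open node. By (a), there are at most $2\tau$ choices for each closing node. The expected number of surviving copies is at most
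\[
k^{-v}\cdot d^2\cdot d^{v-1-q}(2\tau)^q=O(D^vd^{1-0.373q})=O(d^{1-0.367q})=O(d^{-0.1}).
\]

\item $q\le2$, and so $v\le30$. A $2$-connected outerplanar graph that is not a cycle has an inner face with exactly one chord. If the girth is at least five, the rest of that face is a long ear. So $F$ is not outerplanar, and it contains a subdivision of $K_{2,3}$ or of $K_4$~\cite{CH67}. A triangle-free subdivision of $K_4$ contains one of $K_{2,3}$. Hence a clean subdivision of $K_{2,3}$ with at most $30$ nodes must survive. By Lemma~\ref{lem:theta}, this has probability $O(D^{30}d^{-0.02})=O(d^{-0.008})$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Let $\mathcal A$ be the assumed algorithm, repeated $O(\log d)$ times so that it is correct with high probability. We stop as soon as we find a triangle, and answer no if we never find one.
\begin{description}
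\item[Step 1: Remove the dense pieces.] Apply Lemma~\ref{lem:peel}. Then list the exceptional $2$-paths, by scanning $N(x)$ for each $x$ and each $y\in Y(x)$. There are at most $d^{3.999}$ of them, and this step takes $\tilde O(d^{3.999})$ time.

\item[Step 2: Split at random.] Split each part of $G$ into $k$ buckets, placing the nodes independently and uniformly. With high probability each bucket has $O(dD)$ nodes, and each node has $O(D)$ neighbors in each bucket. A choice of one bucket from each part induces a graph $J$ of size $O(dD^2)$. Every triangle of $G$ lies in one of these $k^3$ graphs. Building them takes $\tilde O(k^3dD^2)=\tilde O(d^4/D)$ time.

\item[Step 3: Clean.] In each $J$, delete one edge from every exceptional $2$-path and every $4$-cycle. Before deleting an edge, check in $\tilde O(D)$ time that it is in no triangle of $J$. A given $2$-path lies in one of the graphs $J$ in expectation, so the exceptional paths cost $\tilde O(d^{3.999}D)=\tilde O(d^{3.9994})$ expected time.

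To find the $4$-cycles, note that each has two opposite nodes $x,y$ in the same part, and so in the same bucket. List the $O(d^3D)$ paths of length two in $G$ whose ends share a bucket, and group them by their ends. Pairs with $y\in Y(x)$ are already taken care of. For each other pair, go over all pairs of its at most $2\tau$ common neighbors. This takes $\tilde O(d^3D\tau)$ time. The graph $G$ has at most $2d^4\tau$ cycles $x,z,y,z'$ with $y\notin Y(x)$, and each lies in $1/k$ of the graphs $J$ in expectation. So deleting them takes $\tilde O(d^3D^2\tau)=\tilde O(d^{3.63})$ expected time.

\item[Step 4: Call $\mathcal A$.] Run $\mathcal A$ on each cleaned graph $J$. This takes $\tilde O\big(k^3(dD^2)^{1.0001}\big)=\tilde O(d^{3.99971})$ time in total. Whenever it accepts, search $J$ for a triangle by brute force, in $\tilde O(dD^3)$ time.
\end{description}
If $G$ has a triangle, then one is found in Step 1 or 3, or one survives in some $J$ and we find a triangle in Step 4. It remains to bound the cost of the unsuccessful searches in Step 4. Each of them is on a graph $J$ that is clean but not $h$-thin. By Lemma~\ref{lem:random}, the expected number of such graphs is $O(k^3d^{-0.008})$, so these searches take $\tilde O(d^{3.992})$ expected time.

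Thus, outside failure events of negligible probability, the expected running time is $\tilde O(d^{3.99971})$. We abort after $d^{3.9998}=O(n^{1.9999})$ steps. By Markov's inequality, the answer is correct with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a tripartite graph $J$, build $\Gamma_H(J)$ and run the $H$-detection algorithm on it. By Theorem~\ref{thm:embed}, this algorithm satisfies the assumption of Theorem~\ref{thm:thin} with $h=|E(H)|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF23}
A.~Abboud, K.~Bringmann, and N.~Fischer.
Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics.
In \emph{STOC}, 2023.

\bibitem{ABKZ22}
A.~Abboud, K.~Bringmann, S.~Khoury, and O.~Zamir.
Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond.
In \emph{STOC}, pages 1487--1500, 2022.

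\bibitem{AKLS22}
A.~Abboud, S.~Khoury, O.~Leibowitz, and R.~Safier.
Listing 4-cycles.
arXiv:2211.10022, 2022.

\bibitem{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem{AYZ95}
N.~Alon, R.~Yuster, and U.~Zwick.
Color-coding.
\emph{Journal of the ACM}, 42(4):844--856, 1995.

\bibitem{ABZ26}
A.~Amanov, M.~van den Berg, and J.~Zuiddam.
Multiplying matrices via polynomials: exposition and barriers.
arXiv:2610.30054, 2026.

\bibitem{BDG07}
G.~Bagan, A.~Durand, and E.~Grandjean.
On acyclic conjunctive queries and constant delay enumeration.
In \emph{CSL}, 2007.

\bibitem{BB13}
J.~Brault-Baron.
\emph{De la pertinence de l'\'enum\'eration: complexit\'e en logiques propositionnelle et du premier ordre}.
PhD thesis, Universit\'e de Caen, 2013.

\bibitem{BG25}
K.~Bringmann and E.~Gorbachev.
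A fine-grained classification of subquadratic patterns for subgraph listing and friends.
In \emph{STOC}, 2025.

\bibitem{CH67}
G.~Chartrand and F.~Harary.
Planar permutation graphs.
\emph{Annales de l'Institut Henri Poincar\'e B}, 3(4):433--438, 1967.

\bibitem{CGL17}
Y.~Chen, M.~Grohe, and B.~Lin.
The hardness of embedding grids and walls.
In \emph{WG}, 2017.

\bibitem{DV22}
M.~Dalirrooyfard and V.~Vassilevska Williams.
Induced cycles and paths are harder than you think.
In \emph{FOCS}, 2022.

\bibitem{JX23}
C.~Jin and Y.~Xu.
Removing additive structure in 3SUM-based reductions.
In \emph{STOC}, pages 405--418, 2023.

\bibitem{KP82}
L.~Kirby and J.~Paris.
Accessible independence results for Peano arithmetic.
\emph{Bulletin of the London Mathematical Society}, 14(4):285--293, 1982.

\bibitem{Lin18}
B.~Lin.
The parameterized complexity of the $k$-biclique problem.
\emph{Journal of the ACM}, 65(5), 2018.

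\bibitem{Even26}
Listing even cycles --- all for the price of one (plus shipping).
arXiv:2612.44451.

\bibitem{NO06}
J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez.
Tree-depth, subgraph coloring and homomorphism bounds.
\emph{European Journal of Combinatorics}, 27(6):1022--1041, 2006.

\bibitem{OpenAI26}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, \url{github.com/openai/math}, October 2026.

\bibitem{Yan81}
M.~Yannakakis.
Algorithms for acyclic database schemes.
In \emph{VLDB}, 1981.

\end{thebibliography}

\end{document}
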